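# A rigid reduced curve singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a singular reduced complex curve germ with $T^1=0$. This disproves the conjecture that there are no rigid reduced curve singularities. The curve is Gorenstein, its branches are smooth, and its module of differentials is torsion free. So Berger's conjecture fails for Gorenstein curves.

## 1. Introduction

A singularity is rigid if its cotangent cohomology group $T^1$ vanishes. An old conjecture says that there are no rigid reduced curve singularities and no rigid normal surface singularities; see [Gr] for a survey. For surfaces it was recently proved by Chen, Hu, Wu and Yau [CHWY]. For curves it is known in special cases, such as smoothable or monomial curves. We show that it is false in general.

**Theorem:** *There is a singular reduced Gorenstein curve germ over $\mathbb C$, with smooth branches, for which $\Omega^1$ is torsion free and $T^1=0$.*

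For a reduced curve $T^1$ is dual to the torsion of $\Omega^1\otimes\omega$. For Gorenstein curves the problem therefore coincides with Berger's conjecture that a singular curve always has torsion in $\Omega^1$. Gao [Ga] has disproved Berger's conjecture. His curve is not Gorenstein, so his result does not decide rigidity. We take two ideas from it: perturbing a cone by terms of high order, and using finite geometries to obtain cones whose torsion sits in degree two. Lopatkin [Lo] proved the latter property for the subspace lattice over $\mathbb F_2$.

The proof has three ingredients.

1. A Gorenstein cone over a finite set has a rigid deformation if the dual of its torsion is cyclic and the torsion ends in low degree.
2. An explicit algebra, the *detector*, has cyclic dual torsion in degrees $\ge3$.
3. Gluing cones along branches removes linear forms without creating uncontrolled torsion. We do this twice: first to take care of degree two, and again after making the algebra Gorenstein.

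Section 2 contains the rigidity criterion and the general tools. Section 3 describes two families of cones, and Section 4 the detector. The gluing procedure is explained in Section 5. The cone is assembled in Section 6, and its torsion is computed in Section 7. The example is very large, and some choices are made at random. We do not know whether an irreducible example exists.

**Notation:** Graded algebras are commutative, defined over $\mathbb C$, and taken without their part of degree zero; we put $A_0=\mathbb C$ when needed. They are *standard* if generated in degree one. We write $|f|$ for the degree, $A\#B=\bigoplus A_k\otimes B_k$, $A^{(2)}=\bigoplus A_{2k}$, and $\mathbb C[V]$ for the subalgebra generated by $V$.

## 2. Cones and cocycles

**(2.1)** Let $A$ be standard and $\Omega_A$ the module of differentials of $\mathbb C\oplus A$. The forms $[f,g]=|f|\,f\,dg-|g|\,g\,df$ span the kernel $\tau_A$ of contraction with the Euler field. One has $\Omega_A=dA\oplus\tau_A$, and $\tau_A$ is generated by $(\tau_A)_2=\Lambda^2A_1$.

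A *cocycle* of degree $k$ is a functional $\gamma$ on $(\tau_A)_k$. Cocycles form a module by $(h\gamma)(\alpha)=\gamma(h\alpha)$. The form $\gamma(f,g):=\gamma([f,g])$ is alternating and satisfies
$$\gamma(f,gh)=\gamma(fg,h)+\gamma(fh,g).\tag{1}$$
Equivalently, a cocycle is a bilinear form on $A_{k-1}\times A_1$ with $\sum_i\gamma(y_1\cdots\widehat{y_i}\cdots y_k,y_i)=0$ for all $y_i\in A_1$.

**(2.2)** A *cone* on a finite set $\Gamma$ is a graded algebra $S$ with $S_k\subset\mathbb C^\Gamma$ and pointwise multiplication. Here $S_0$ denotes the constants, and $S_k=0$ for $k<0$. The cone is *self-dual of level $a$*, with *weights* $\eta_x\ne0$, if $S_k^\perp=S_{a-k}$ for all $k$ under $\langle f,g\rangle=\sum\eta_xf(x)g(x)$. By Rosenlicht's description of $\omega$, the ring $\mathbb C\oplus S$ is then a Gorenstein curve.

**Proposition:** *Let $R$ be a standard self-dual cone of level $a$. Suppose that every cocycle is a multiple of one cocycle $\beta$ of degree $m<a/2$. Then $\mathbb C\oplus R$ is the tangent cone of a reduced Gorenstein curve germ with smooth branches, torsion free $\Omega^1$ and $T^1=0$.*

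**Proof:** View $\mathbb C\oplus R$ in $K=\mathbb C^\Gamma[s]$, with quotient $\bar K$, and put $e=a-m$. Extend $\beta$ by zero on $dR$. The rule $\langle\xi g,f\rangle=\beta(f\,dg)$ defines a derivation $\xi\colon R\to\bar K$ of degree $e$. By hypothesis the induced map $\xi\colon\tau_R\to\bar K$ is injective.

Lift $\xi$ to a linear map $R\to K$ vanishing in degrees $>m$. Since $e>m$ and $2e>a$, the element
$$(f+\xi f)(g+\xi g)-fg-\xi(fg)$$
lies in $R_{>m}$. So the constants and the elements $f+\xi f$ form a ring. Let $\mathcal O$ be its local ring at the origin. It has tangent cone $\mathbb C\oplus R$, so it is Gorenstein with smooth branches. Since $\Omega_R$ maps onto $\operatorname{gr}\Omega_{\mathcal O}$, we have $\dim\Omega_{\mathcal O}/d\mathcal O\le\dim\tau_R$.

Define $\iota(f\,dg)=f\,s\,\partial_sg$ on $\Omega_{\mathcal O}$. This map is injective on $d\mathcal O$, and the initial forms of $\iota(d\mathcal O)$ lie in $R$. Let $0\neq\alpha=\sum f\,dg\in(\tau_R)_k$ and lift it to $\alpha'=\sum(f+\xi f)\,d(g+\xi g)$. Because $\sum|g|fg=0$, the series $\iota(\alpha')$ begins in degree $k+e$, with a term whose class in $\bar K$ is $e\,\xi(\alpha)\ne0$. Hence $\iota(\Omega_{\mathcal O})/\iota(d\mathcal O)$ has dimension at least $\dim\tau_R$, and $\iota$ is injective.

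Thus $\Omega_{\mathcal O}$ is torsion free. As $\mathcal O$ is reduced and Gorenstein, $T^1=\operatorname{Ext}^1(\Omega_{\mathcal O},\mathcal O)=0$. $\square$

**(2.3)** Take several self-dual cones of level $a$, and disjoint pairs $(x,x')$ of their points connecting them all. For each pair choose a scalar $c$ with $\eta_x+c^a\eta_{x'}=0$. The *union* is the algebra of all tuples $f$ with $f(x')=c^{|f|}f(x)$. The *sum* is its restriction to the unglued points. This is a variant of the connected sum of [AAM].

**Lemma:** *The sum is self-dual of level $a$. If the cones are standard and on each of them the glued points are independent in degree $j$, then union and sum agree in degrees $\le a-j$.*

**Proof:** Let $G_k$ be the space of all functions satisfying the gluing conditions in degree $k$. Then $G_k^\perp$ consists of the functions in $G_{a-k}$ supported on the glued points. Intersecting with $G$ and dividing by $G^\perp$ preserves orthogonal complements. Finally, an element of degree $k$ supported on glued points gives a relation among them in degree $a-k$. $\square$

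**Corollary:** *Let $S,S'$ be standard and self-dual of even level $a$. Let $X,X'$ be sets of their points which are independent in degree $a/2$. Then $S\#S'$ restricts to a self-dual cone of level $a$ on a set containing $X\times X'$, with weights $\eta\eta'$ on $X\times X'$.*

**Proof:** Since $S_{a/2}=S_{a/2}^\perp$, the complement of a set of points forming a basis of $S^*_{a/2}$ is again a basis. Choose bases $U\supset X$ and $U'$, with $U'$ disjoint from $X'$. Glue the cones on $\{u\}\times\Gamma'$ and $\Gamma\times\{u'\}$ along $U\times U'$, using weights $\eta\eta'$ and $-\eta\eta'$. Restriction to $U$ and to $U'$ is injective in degrees $\le a/2$ and surjective in degrees $\ge a/2$. In both cases every element of the union extends to $S\#S'$. $\square$

**(2.4) Definition:** An algebra $A$ is *inert* if it is standard and $(\tau_A)_3=0$. An ideal is inert if it is inert as an algebra.

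An inert algebra has no cocycles of degree $\geq 3$. If $I$ is an inert ideal in a standard algebra $A$, then (1) shows that every cocycle of degree $\ge3$ vanishes on $I\times A$, so it comes from $A/I$. Hence quotients and extensions of inert algebras are inert, and so are sums of inert ideals.

**(2.5)** Let $S$ be standard and $\mathfrak a$ a module generated in degree one. Among the trilinear forms in $(n,x,y)\in\mathfrak a_1\times S_1\times S_1$, let $X_1,X_2,X_3$ be those which factor through $nx\otimes y$, through $ny\otimes x$ and through $n\otimes xy$, respectively.

We call $\mathfrak a$ *distributive* if $f_1+f_2+f_3=0$ with $f_i\in X_i$ forces $f_i\in X_1\cap X_2\cap X_3$. We call it *good* if moreover $\mathfrak a\otimes_SS\to\mathfrak a$ is bijective in degrees $\ge3$. (Recall that $S$ has no unit.) For a point $x$ of $S$ let $\langle x\rangle$ be the restriction of $S$ to $x$.

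**Lemma:**

1. *$S$ is inert if and only if it is distributive over itself. In that case the modules $\langle x\rangle$ are good, and $S$ is good if it is quadratic.*
2. *Segre products preserve distributive modules, good modules and inert algebras.*
3. *If $S$ is inert, so is $S^{(2)}$. If $S$ is also quadratic, the $S^{(2)}$-module $\bigoplus S_{2k-1}$ is good.*

**Proof:** Let $\sigma$ interchange $x$ and $y$. The functionals on $(\mathfrak a\otimes\Omega_S)_3$ are the $f\in X_1$ with $f+\sigma f\in X_3$. For a distributive module they are $\sigma$-invariant. Conversely, this invariance and $X_1\cap X_2\subset X_3$ imply distributivity. Indeed, $f_1+\sigma f_2$ is such a functional, and $f_1-\sigma f_2$ is always invariant.

(1) For $\mathfrak a=S$ invariance means $\tau_3=0$, and the forms in $X_1\cap X_2$ are symmetric. Both properties pass to $\langle x\rangle$. The remaining assertions hold because the modules have linear presentations.

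(2) Distributivity says that $X_i=X_0\oplus X_i'$ with $X_0,X_1',X_2',X_3'$ independent. This is stable under tensor products. Moreover $(\mathfrak a\otimes_S\mathfrak a')_k$ is the quotient of $\mathfrak a_1\otimes S_1^{\otimes k-2}\otimes\mathfrak a_1'$ by the kernels of its maps to the spaces $\mathfrak a_i\otimes\mathfrak a'_{k-i}$. So tensor products of Segre products are computed factor by factor.

(3) Put $V=S_1$. A functional as above gives a form $F$ on $S^3V\otimes S^2V=S_5V\oplus S_{41}V\oplus S_{32}V$. The relation $x^2\cdot y^2=(xy)^2$ forces it to vanish on $S_{32}V$. Therefore
$$F(w;x_1x_2)=f(wx_1;x_2)+f(wx_2;x_1)$$
for some form $f$ on $S^4V\otimes V$. Let $g$ be a quadratic relation of $S$. Then $f(gx_3x_1;x_2)$ is symmetric in $x_1,x_3$ and alternating in $x_1,x_2$, hence zero. Also $F(w;g)=0$. So $f(x_4x_5\,\cdot\,;\cdot)$ is a functional on $(S\otimes\Omega_S)_3$, and $f$ and $F$ are symmetric.

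This proves invariance for $\bigoplus S_{2k-1}$. It follows for $S^{(2)}$, which is a quotient of a sum of copies of this module. If $S$ is quadratic, the relations of $S_4\otimes S_1$ and $S_2\otimes S_3$ together give those of $S_5$, and similarly in higher degrees. This yields the linear presentation and $X_1\cap X_2\subset X_3$. $\square$

**Corollary:** *Let $S\to A$ be a homomorphism, $\mathfrak a,\mathfrak a'\to A$ maps of $S$-modules, and $\gamma$ a cocycle on $A$ of degree $k\ge3$.*

1. *If $\mathfrak a$ is good, there is $\mu\in\mathfrak a_k^*$ with $\gamma(f,n)=|f|\,\mu(fn)$ for $f\in S$, $n\in\mathfrak a$.*
2. *If $\mathfrak a\mathfrak a'=0$ in $A$, then $\gamma$ on $\mathfrak a\times\mathfrak a'$ factors through $\mathfrak a\otimes_S\mathfrak a'$. It vanishes if, in some Segre factor, the two modules are $\langle x\rangle$ and $\langle x'\rangle$ for distinct points.*

**Proof:** By (1), $\gamma$ is a functional on $\mathfrak a\otimes\Omega_S$. By invariance it factors through Euler contraction to $\mathfrak a\otimes_SS$. The second part also follows from (1), since $\langle x\rangle\otimes\langle x'\rangle$ sits in degree two. $\square$

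## 3. Two families of cones

**(3.1)** Let $W$ have dimension $d$ over $\mathbb F_q$. Its subspaces of dimension $1,2,3$ are called atoms, lines and planes. The points of the *subspace cone* $\mathcal M(W)$ are all subspaces $F\subset W$. It is generated by the linear forms
$$y_0(F)=q^{-\dim F},\qquad y_v=y_0\cdot 1_{v\subset F}\quad(v\text{ an atom}).$$
Its weights are $\eta_F=(-1)^jq^{\binom j2}$, where $j=\dim F$.

For $G\ne0$ let $y_G$ be the product of the $y_v$ over a basis of $G$. These elements and $1$ form a basis over the polynomial ring in $y_0$. The cone is quadratic: its relations are $y_v^2=y_0y_v$, and $y_uy_v=y_uy_w$ for distinct collinear atoms.

Möbius inversion gives $\mathcal M_k\perp\mathcal M_{d-1-k}$. By the symmetry of the Gaussian binomials, $\mathcal M(W)$ is self-dual of level $d-1$; compare [MN]. The constant function $1=y_0+(q-1)\sum y_v$ is a linear form. Restriction to the subspaces of $W'\subset W$ gives $\mathcal M(W')$ with the same weights.

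**Proposition:** *Let $\Xi$ be a union of $s\ge1$ subspaces, with $q>10s$. Then the ideal $I_\Xi$ of the points $F\subset\Xi$ is inert. In particular $\mathcal M(W)$ is inert for $q>10$.*

**Proof:** Call the atoms outside $\Xi$ free. The $y_v$ with $v$ free generate $I_\Xi$ as an algebra. Let $\gamma$ be a cocycle of degree 3, and put $g(\ell,v)=\gamma(y_\ell,y_v)$. For distinct free atoms,
$$g(vw,u)+g(uw,v)+g(uv,w)=0.\tag{2}$$
For collinear atoms this gives $g(\ell,v)=0$ when $v\subset\ell$. It follows that $\gamma(y_w^2,y_v)=0$.

Now fix a plane and a free atom $u$ in it. The lines not through $u$ are the points of an affine plane, whose lines are the atoms $\ne u$. The function $G=g(\cdot,u)$ is defined except at the at most $s$ lines contained in $\Xi$. Through each point of its domain, and in each direction, there are at most $s$ non-free affine lines. By (2), the alternating sum of $G$ over a parallelogram with free sides vanishes.

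Fix a vector $\alpha\neq0$ and consider $G(x+\alpha)-G(x)$ for $x$ on a free line of direction $\alpha$. Its value at $x$ is shared by all but $(3s+1)q$ points, so it is constant. Summing along a line shows that it is zero. Thus $G$ is constant on free lines, and hence constant. So within the plane $g(\ell,u)$ depends only on $u$, and (2) gives $g=0$. $\square$

**(3.2)** Let $q>10$ be odd. The points of the *orthogonal cone* $\mathcal Q_d(q)$ are the maximal totally singular subspaces $L$ of the split quadratic space $\mathbb F_q^{2d}$. It is generated by $1$ and the functions $y_v=1_{v\subset L}$. Its weights are $\pm1$, according to the family of $L$. For fixed $d\ge5$ it has at least $q^{\binom d2}$ points, and its parts of degree one and two have dimensions of order $q^{2d-3}$ and $q^{4d-10}$. This follows from the proof below and the multiplicities in [BCN, Theorem 9.4.3].

**Proposition:** *The cone $S=\mathcal Q_d(q)$ is self-dual of level $d-1$, inert and quadratic. Restriction to the $L$ containing a singular atom $e$ gives $S'=\mathcal Q_{d-1}(q)$, with inert kernel.*

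**Proof:** After rescaling its points, $S$ is a quotient of a subspace cone, so it is inert. Call two points adjacent if they meet in codimension one. Direct counting shows that the adjacency operator acts on $S_k/S_{k-1}$ by $(q^{d-k}-q^k)/(q-1)$. So $S_k$ is the sum of the first $k+1$ eigenspaces. Multiplication by $\eta$ changes the signs of the eigenvalues, which gives self-duality.

*The kernel.* The ideal $I=(y_w:w\not\perp e)$ is inert by (3.1). We show that it is the kernel. The unipotent radical $\mathcal U\cong e^\perp/e$ of the stabiliser of $e$ permutes the singular $w\not\perp e$ simply transitively. Those contained in a given $L\not\supset e$ form a coset of the image $\bar L$ of $L\cap e^\perp$.

Hence the Fourier component of $y_w$ belonging to $0\ne\chi\in e^\perp/e$ vanishes if $\chi$ is not singular. Otherwise it is a Fourier transform of the $y_v$, where $v\ne e$ runs through the line $\ell=\langle e,\chi\rangle$. So $I$ contains all differences of these $y_v$, and $\mathcal U$ acts trivially on $S/I$.

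An invariant function is a pair of functions of $\bar L$, one for $L\supset e$ and one for $L\not\supset e$. Taking orbit sums of the $y_G$ shows that the invariants of degree $k$ are the pairs $(q^kf+g,f+g')$ with $f\in S'_k$ and $g,g'\in S'_{k-1}$. It also shows that $(0,g')\in I$. So an invariant with vanishing first component lies in $I$.

*The relations.* Let $\tilde S$ be defined by the quadrics of $S$, and use induction on $d$. The ideal $y_v\tilde S$ is killed by the $y_w$ with $w\not\perp v$. By induction and the description of the kernel, it injects into $S$.

For a singular line $\ell$ the ideal $\sum_{v\subset\ell}y_v\tilde S$ injects too. Indeed, if $\sum y_vf_v=0$ in $S$, each summand is supported on the $L\supset\ell$. By duality it is then a multiple of $y_\ell$, and $y_\ell\tilde S$ injects.

If $G$ contains $w\not\perp e$, then $y_G$ is the product of $y_w$ with the orbit sum of $y_{G\cap e^\perp}$. So every nontrivial Fourier component of $\tilde S$ lies in one of the ideals just considered. The kernel of $\tilde S\to S$ is therefore fixed by all the groups $\mathcal U$. They generate a group which is transitive on the singular subspaces of each dimension $<d$, and on each family of maximal ones. Its invariants in $\tilde S_k$ are spanned by $1$ and, for $k\ge d$, the indicator of one family. These inject. $\square$

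**(3.3)** Let $S=\mathcal Q_d(q)$, with $d\ge10$ and $q$ large.

**Lemma:** *There are disjoint sets of points $Y_0,\dots,Y_\rho$, with $\rho^2\ge\dim S_1$, such that each is a basis of $S_1^*$ and their union is independent in degree two.*

**Proof:** A matroid on $\Gamma$ with a transitive group satisfies $\operatorname{rk}Z\ge\operatorname{rk}\Gamma\cdot|Z|/|\Gamma|$. Put $\rho+1=\lfloor\dim S_2/\dim S_1\rfloor$. We use the min–max formulas for matroid union and intersection [Sch, Chapters 41, 42]. The $(\rho+1)$-fold union of the linear matroid has rank
$$\min_Z\big(|\Gamma\setminus Z|+(\rho+1)\operatorname{rk}Z\big)=(\rho+1)\dim S_1.$$
The largest set independent both in this union and in degree two has size $\min_Z(\operatorname{rk}_1Z+\operatorname{rk}_2(\Gamma\setminus Z))$, which is the same number. $\square$

Put $U=Y_1\cup\dots\cup Y_\rho$. The *network* of depth $\delta$ is the restriction of $S^{\#\delta}$ to
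$$\bigcup_{i=1}^\delta U^{i-1}\times\Gamma\times Y_0^{\delta-i}.$$
It is inert. It consists of copies of $S$, its *cells*, arranged in $\delta$ layers. With weights $(-1)^i\prod\eta$ in layer $i$, it is their union in the sense of (2.3). In degree one this holds because the values on $Y_0^\delta$ determine everything. In higher degrees it holds because $Y_0\cup U$ is independent.

We call $Y_0^\delta$ the *inputs* and $U^\delta$ the *outputs*. The outputs split into $\rho^\delta$ bases of the dual of the space of linear forms.

## 4. The detector

**(4.1)** From now on $m=1000$, $q$ is a large prime, and $W=\mathbb F_q^{2m-1}$. Put $M=\mathcal M(W)^{(2)}$. The function spaces $\mathfrak n_k=\mathcal M_{2k-1}$ and $\mathfrak n'_k=\mathcal M_{2k-2}$ form ideals of $M$, and $\mathfrak n'=\mathfrak n^2$ in degrees $\ge2$. The module $\mathfrak n$ is good by (2.5). Put
$$D=M/\mathfrak n,\qquad N=\mathfrak n/\mathfrak n',\qquad \psi(f)=\sum\eta_Ff(F)\quad(f\in M_m).$$
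The functional $\psi$ kills $\mathfrak n'$ and gives perfect pairings $D_j\times N_{m-j}\to\mathbb C$. We have $D_m=0$ and $N_{m+1}=0$.

For a standard cone $S$ with distinct points let
$$S^+=M\#S+\mathfrak n^\Gamma\subset M^\Gamma.$$
An element of $S^+$ is an element of $D\#S$ together with a lift to $M$ of its value at each point $x$. We call this copy of $M$ the *leaf* at $x$, and write $\mathfrak n_x$ for its ideal $\mathfrak n$. Projection to the second summand is a derivation $\partial\colon S^+\to N\#(\mathbb C^\Gamma/S)$. Weights with $\eta\perp S_m$ therefore give a cocycle of degree $m$,
$$\beta_S(f\,dg)=\sum_x\eta_x\,\psi\big((f\,\partial g)(x)\big).$$

**Lemma:** *Let $S$ be inert. A cocycle $\gamma$ of degree $k\ge3$ on $S^+$ is determined by functionals $\lambda_x\in N_k^*$ with*
$$\gamma(f,n)=|f|\,\lambda_x(fn)\quad(n\in\mathfrak n_x),\qquad\sum\lambda_x\otimes\mathrm{ev}_x=0\ \text{ on }N_k\otimes S_k.$$
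*If $S$ is self-dual of level $m$, every such family comes from a multiple $h\beta_S$, and then $\lambda_x=\eta_x\psi(h(x)\,\cdot)$.*

**Proof:** Corollary (2.5) gives the formula for $f\in M\#S$, and shows that $\gamma$ vanishes on pairs from different leaves. An element of $\mathfrak n\#S$ is the sum of its components in the leaves. So the formula holds for $f\in\mathfrak n_x$ as well, and antisymmetry gives $\lambda_x(\mathfrak n')=0$. The relation holds because $M\#S$ is inert. The last assertion is duality. $\square$

**(4.2)** Let $E=\mathcal Q_{m+1}(q_E)$, for another large prime $q_E$. Choose a basis of $E_1^*$ consisting of points. Call these *special* and the other points *ordinary*. By duality, restriction of $E_j$ to the ordinary points is injective for $j<m$.

An element of the *detector* $\Pi$ consists of the following data:

- an element $f\in D\#E\#E\#D$ (the *centre*);
- for each ordinary $p$, a lift $f_p\in D\#E\#M$ of $f(p,\cdot)$ (the *rows*);
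- for each ordinary $p'$, a lift in $M\#E\#D$ of $f(\cdot,p')$ (the *columns*);
- for each $x=(p,p',z)$ with $p$ ordinary, $p'$ special and $z$ a point of $M$, a lift to $M$ of $f_p(p',z)\in D$ (the *leaves* of the rows), and likewise for the columns.

The inert algebra $Q=M\#E\#E\#M$ maps to $\Pi$. So do the good $Q$-modules
$$\mathfrak b_p=M\#\langle p\rangle\#E\#\mathfrak n,\qquad\mathfrak b'_{p'}=\mathfrak n\#E\#\langle p'\rangle\#M,\qquad\mathfrak n_x.$$
Here $\mathfrak b_p$ is supported on row $p$ and its leaves. All these images together span $\Pi$, so $\Pi$ is standard.

Put $\eta_{pp'}=q\,\eta_p\eta_{p'}$ and $\Psi=\psi\otimes\psi$. Enlarge $\Pi$ for a moment by including, for ordinary $p,p'$, a common lift $f_{pp'}\in M\#M$ of the values of row $p$ and column $p'$. Each row and each column now gives a map to $(E\#M)^+$. Pull back $\beta_{E\#M}$ along these maps, with weights $\eta_{pp'}\eta_z$ for the rows and $-\eta_{pp'}\eta_z$ for the columns, and add.

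On the differentials of the added ideals $\mathfrak n\#\mathfrak n$, the contributions of row and column cancel. Multiples of these ideals give zero, since $\psi(\mathfrak n')=0$. So we obtain a cocycle $\beta_\Pi$ on $\Pi$. We write $\eta_x$ for the weight just given to a leaf $x$.

**Theorem:** *Every cocycle $\gamma$ on $\Pi$ of degree $k\ge3$ is a multiple of $\beta_\Pi$.*

**Proof:** We apply Corollary (2.5). The cocycle vanishes on pairs from different rows or different leaves, and on a row paired with a leaf not on it. The same holds for columns. For $f\in Q$, $n\in\mathfrak n_x$, $b\in\mathfrak b_p$ and $b'\in\mathfrak b'_{p'}$ we have
$$\gamma(f,n)=|f|\lambda_x(fn),\quad\gamma(f,b)=|f|\mu_p(fb),\quad\gamma(f,b')=|f|\mu'_{p'}(fb'),\quad\gamma(b,b')=k\,\sigma_{pp'}\big(b(p')b'(p)\big),$$
with $\sigma_{pp'}$ a functional on $\mathfrak n\#\mathfrak n$.

An element $v\in\mathfrak n\#E\#E\#M$ is the sum of its components in the $\mathfrak b'_{p'}$ and in the leaves of the rows, and symmetrically. As in (4.1), it follows that the functionals above determine $\gamma$. It also follows that $\lambda_x$ kills $\mathfrak n'$ and that $\mu_p$ kills $M\#E\#\mathfrak n'$.

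For $h\beta_\Pi$ the functionals are as follows, with sums over ordinary points:
$$\begin{aligned}\lambda_x&=\eta_x\psi(h_x\,\cdot),&\sigma_{pp'}&=\eta_{pp'}\Psi(h_{pp'}\,\cdot),\\ \mu_p&=-\textstyle\sum_{p'}\eta_{pp'}\Psi(h_{pp'}\,\cdot)\otimes \mathrm{ev}_{p'},&\mu'_{p'}&=\textstyle\sum_p\eta_{pp'}\Psi(h_{pp'}\,\cdot)\otimes\mathrm{ev}_p.\end{aligned}\tag{3}$$

For special $p'$ put $\sigma_{pp'}=\sum_z\lambda_{(p,p',z)}\otimes\mathrm{ev}_z$, a functional on $N\#M$. The elements of $\mathfrak n\#E\#\mathfrak n\subset\mathfrak b_p$ are sums of elements of leaves. So on them $\mu_p$ is the sum of the special $\sigma_{pp'}\otimes\mathrm{ev}_{p'}$. For the same reason the ordinary $\sigma_{pp'}$ factor through $N\#N$. Expanding $\gamma(b,v)$ and $\gamma(f,v)=0$ now gives
$$\sum_{\text{all }p'}\sigma_{pp'}\otimes\mathrm{ev}_{p'}=0\quad\text{on }\mathfrak n\#E\#\mathfrak n,\tag{4}$$
$$\sum_{p'\text{ ord.}}\mu'_{p'}\otimes\mathrm{ev}_{p'}+\sum_{p\text{ ord.},\ p'\text{ sp.}}\sigma_{pp'}\otimes\mathrm{ev}_{(p,p')}=0\quad\text{on }\mathfrak n\#E\#E\#M.\tag{5}$$
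If $k>m$, all the functionals vanish. Otherwise put $j=m-k$. We subtract multiples of $\beta_\Pi$ in three steps.

*First step.* The special points are independent, so by (4) every $\sigma_{pp'}$ kills $N\#\mathfrak n'$. On $N\#N$ write $\sigma_{pp'}=\eta_{pp'}\Psi(h_{pp'}\,\cdot)$ with $h_{pp'}\in(D\#D)_j$. By (4) the rows of this array belong to $E_j$. By symmetry so do the columns. Since $E_j$ is determined by the ordinary points, the array comes from an element of $Q_j$. Subtract the corresponding multiple. The ordinary $\sigma_{pp'}$ now vanish, the special ones factor through $N\#D$, and $\mu'_{p'}$ factors through $N\#E\#D$.

*Second step.* If $j=0$, the remaining $\sigma$ and $\mu'$ vanish because $D_m=0$. Let $j>0$. Consider arrays $\rho_{pp'}\in(N\#D)_k^*$, with $p$ ordinary, whose rows annihilate $E_k$. By (3), each is realised by some $h\in\sum\mathfrak b_p$, in the sense that
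$$\sigma_{pp'}=\rho_{pp'}\ \ (p'\text{ special}),\qquad\mu'_{p'}=\sum_p\rho_{pp'}\otimes\mathrm{ev}_p\ \ (p'\text{ ordinary}).$$
The special entries can be prescribed, so we can remove the special $\sigma_{pp'}$. By (5) the family $(\mu'_{p'})$ then annihilates $E_k$ in the variable $p'$. Lifting it through a linear section of the surjection $\mathbb C^{\{p\text{ ord.}\}}\to E_k^*$ gives an array which removes it too.

*Third step.* Now $\sum_z\lambda_{(p,p',z)}\otimes\mathrm{ev}_z=0$ on $N\#M$. For $j=0$ this forces $\lambda=0$. For $j>0$ we have $M_k^\perp=\mathfrak n'_j$. So these $\lambda$ come from an element of $M\#E\#\mathfrak n'\subset\mathfrak b_p$, which changes no other functional.

The last two steps do not affect the $\mu_p$ or the leaves of the columns. Repeating them for the columns leaves $\gamma=0$. $\square$

**(4.3)** Let $\Pi^0=\Pi/\sum\mathfrak n_x$. Choose a basis $\Gamma_1$ of $E_1^*$ among the ordinary points. The *terminals* of $\Pi$ are the following leaves:

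- on every row and column, those with $\dim z\le1$;
- on the rows $p\in\Gamma_1$, also those with $\dim z=2$.

The $z$ of dimension $\le1$ form a basis of $\mathfrak n_1^*$, and those of dimension $\le2$ a basis of $M_1^*$. So evaluation identifies $\Pi^0_1$ with the $D_1$-valued functions on the terminals.

For $p\notin\Gamma_1$, the forms dual to the terminal $(p,p',z)$ are $D_1\otimes e\otimes n$ in row $p$. Here $e\in E_1$ and $n\in\mathfrak n_1$ are the basis vectors dual to $p'$ and $z$. We call $(e,n)$ the *type* of the terminal. The same applies to columns.

Let $\mathcal H\subset Q_{m-2}$ consist of the elements which vanish whenever $p$ or $p'$ is special. The functions in $E_{m-2}$ vanishing at the special points have codimension at most $\dim E_1+\dim E_2$ among all functions. So they take arbitrary values on some set $\Gamma_2$ which is disjoint from $\Gamma_1$ and contains at least half of all points.

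## 5. Feeding an algebra from networks

**(5.1)** We start with a standard algebra, the *target*, whose linear forms are described by their values at terminals. We make these values depend on a smaller set of variables.

Let $T$ be large. Take $T^{30}$ *groups*, each a product of networks of equal depth with $b$ inputs in total. The outputs of a group split into bases of size $b$. Divide the terminals into *batches* of size at most $b$.

Each terminal gets an *adder*. This is a subspace cone with one line $\ell_0$ glued to the terminal. Its *inputs* are $0$ and the atoms, and the first input is an atom of $\ell_0$. Each batch gets a list of groups, its *feeders*. The $i$-th inputs of its adders are glued to distinct points of an otherwise unused basis of outputs of the $i$-th feeder.

We use two versions.

- **(I)** The target is a product of detectors. Networks and adders $S$ have level $m$ and are replaced by $S^+$. Gluing identifies the leaves at two points, with scalars as in (2.3).
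- **(II)** The target is a union of cones, and the terminals are unglued points forming a basis dual to its linear forms. We take the union.

The resulting algebra $A$ lies in a product of *pieces*: the groups, the set of adders of each batch, and pieces of the target, to be specified. Leaves are counted with their piece, but the glued leaves of an adder are counted with the other side. Elements with disjoint supports have product zero.

For a batch $B$, let $Z(B)$ consist of its adders and the pieces supporting the forms dual to its terminals. Two batches *meet* if these sets intersect. For a group $G$, let $Z(G)$ consist of $G$ and the sets $Z(B')$ of the batches it feeds. Define $Z(G\setminus B)$ in the same way, omitting $B'=B$.

**(5.2) Lemma:** *Let the length of the lists be bounded, $T$ large, and $r=200$. Assume the following.*

- *There are at most $T^s$ batches, where $s=37$ or $s=39$.*
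- *Each batch meets at most $T^{27}$ others. Apart from at most $T^{12}$ heavy batches, each meets at most $T^{17}$.*
- *Some first feeders are prescribed. No group is prescribed for more than $T^7$ batches, or for more than one heavy batch.*

*Let $\mathcal F$ be a family of at most $T^{40}$ sets of pieces, each intersecting $Z(B)$ for at most $T^{28}$ batches. Then the feeders can be chosen with these properties.*

1. *Each group feeds at most $T^{s-29}$ batches. Apart from prescribed ones, it feeds at most $r$ heavy batches, and at most $r$ batches for which $Z(B)$ intersects a given $Z\in\mathcal F$.*
2. *All but $r$ feeders $G$ of a batch $B$ are regular: they occur once in its list, feed no other heavy batch, and have pairwise disjoint sets $Z(G\setminus B)$.*
3. *If $Z\in\mathcal F$ or $Z=Z(G')$, then $Z(G\setminus B)$ intersects $Z$ for at most $r$ feeders of $B$.*

*Here $\mathcal F$ consists of sets of pieces of the target.*

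**Proof:** Choose the other feeders independently and uniformly. Chernoff's bound gives the first assertion of (1). A group feeds more than $r$ batches from a given set of $T^{28}$ with probability $O(T^{-2r})$, which gives the rest of (1).

Fix all lists except that of $B$, and suppose that they satisfy (1). The batches of any one group then meet $O(T^{27})$ batches. Reveal the feeders of $B$ one at a time. Each condition in (2) and (3) excludes $O(T^{28})$ groups at each step. So $r/2-1$ failures occur with probability $O(T^{-198})$, and each failure spoils at most two feeders. There are fewer than $T^{80}$ conditions. $\square$

**(5.3)** The next lemma recovers, locally, the linear forms that have been removed.

**Lemma:** *Let $V$ and $W$ be spaces of linear forms in a graded algebra, and $k\ge3$. Suppose that $W$ is spanned by forms $w$, each with a set of tails $s$ such that $w+s\in V$ and $sW=0$. Suppose that, given any $k+2$ tails, each $w$ has a tail annihilating them.*

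*Then $\mathbb C[W]_{\ge2}\subset\mathbb C[V]$. Every cocycle $\gamma$ of degree $k$ on $\mathbb C[V]$ gives a cocycle on $\mathbb C[W]$ by $\gamma_W(f,w)=\gamma(f,w+s)$.*

**Proof:** With mutually annihilating tails, $w_1\cdots w_j=\prod(w_i+s_i)$ for $2\le j\le k$. This gives the inclusion, and the defining identity of a cocycle.

If $y\in V$ annihilates all the factors $w_i+s_i$, then $\gamma(w_1\cdots w_{k-1},y)=0$ by (1). Applied to the difference of two tails of $w$, this shows independence of the tail. For a relation $\sum c_ww=0$, choose the $s_i$ first, and then tails $s_w$ annihilating them. Taking $y=\sum c_ws_w$ proves linearity in $w$. $\square$

Forms in $V$ get the tail $0$. We will always use all tails of a given kind whose supports avoid that of $W$. The cocycles $\gamma_W$ are then compatible with enlarging $W$.

**(5.4)** Choose the feeders as in (5.2). Let $\mathfrak c\subset A$ be the ideal of elements supported on one adder of the batch $B$. Let $\mathfrak c^0$ be the ideal of the glued points in the subspace cone; in version (I), take its Segre product with $M$. Then $\mathfrak c=\mathfrak c^0$ in version (II). In version (I), $\mathfrak c=\mathfrak c^0+\sum\mathfrak n_x$, summed over the unglued points.

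Let $y$ be a linear form. Suppose that all but $s$ feeders are regular and have $Z(G\setminus B)$ disjoint from the support of $y$. Suppose also that the field of the adder has more than $10(s+1)$ elements. Let $\Xi$ be the union of $\ell_0$ and the atoms fed by the exceptional feeders.

For each atom $v\not\subset\Xi$, its feeder has a linear form inducing $y_v$ on this adder and zero on the other adders of $B$. Outside the adder these forms have disjoint supports. In version (I) they enter no heavy batch, so by (4.3) they can be tensored with $M_1$. They therefore generate an inert subalgebra
$$\mathfrak t\cong M\#I_\Xi\ \ \text{in (I)},\qquad\mathfrak t\cong I_\Xi\ \ \text{in (II)},\qquad\text{with }\ \mathfrak c^0\subset\mathfrak t.$$
Moreover
$$y=y'+\sum n_x\quad\text{with}\quad y'\,\mathfrak t\subset\mathfrak c^0.\tag{6}$$
In version (II) one takes $y'=y$. In version (I) choose $n_x\in\mathfrak n_x$, at the unglued points of the adder, so that the leaves of $y'$ there are given by one linear section $D_1\to M_1$.

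The quotient $A/\sum\mathfrak c$ lies in the product $\bar A$ of the target and the groups. Let $w$ be a combination of forms dual to terminals in $B$. Any regular feeder $G$ at an atom of $\ell_0$ provides a tail $s\in\bar A_1$ supported in $Z(G\setminus B)$, with $w+s$ coming from $A_1$. If the field of the adder is large, (5.2)(3) allows us to avoid any bounded number of sets $Z(G')$ or $Z\in\mathcal F$.

By (5.3), the image of $A_1$ generates $\bar A_{\ge2}$. Since also $\mathfrak c\subset\mathbb C[A_1]$, *the algebra $A$ is standard.*

## 6. Construction of the cone

Put $a=3m$. We choose the prime $q$ large in terms of $m$ and $r$, then a prime $q'$ large in terms of $q$, and finally $q_E$. Put $T=q_E^{7m}$. Constants in $O(\cdot)$ do not depend on $q_E$.

The first feeding uses networks built from $\mathcal Q_{m+1}(q)$, of minimal depth with at least $T^8$ output bases. The second uses $\mathcal Q_{a+1}(q)$ and $T^{10}$. These networks have $O(T^{16})$ and $O(T^{20})$ inputs. As $|\Gamma_E|>T^{70}$, there is a common multiple $b$ of these two numbers with
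$$|\Gamma_E|/4\le T^{25}b\le|\Gamma_E|/2.$$

**(6.1) The first feeding.** The *core* of a detector is its centre together with the rows in $\Gamma_1$. Divide the other rows into $O(T^{25})$ *bands* of at most $b$ rows. Do this so that $T^{25}$ *main* bands have exactly $b$ rows, all in $\Gamma_2$. Treat the columns in the same way. The core and the bands are the pieces of the detector.

The terminals of the core form one heavy batch. In each band, the terminals of one type form a batch.

Divide the groups into $T^5$ pools of size $T^{25}$. A *round* consists of one detector for each ordered pair of pools and each pair of types. In that detector, the groups of the first pool are prescribed bijectively for the batches of the first type in the main row bands. The second pool and type are used likewise for the columns.

We take $O(\log T)$ rounds, as needed below. There are then at most $T^{11}$ detectors, each with at most $T^{26}$ batches. So (5.2) applies with $s=37$.

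The terminals have weights $\pm q$ or $\pm q^2$. Accordingly we use adders over $\mathbb F_q$ or $\mathbb F_{q^2}$. Glued points then have equal weights up to sign, and the gluing scalars satisfy $c^m=\pm1$.

Let $P^+$ be the algebra given by version (I). Let $P$ be its quotient by the $\mathfrak n_x$ at all glued points, including those between cells. Let $P^0$ be its quotient by all $\mathfrak n_x$. Then $P^0_1$ is the space of $D_1$-valued functions on the inputs of the networks.

Let $\beta$ be the sum of the cocycles of Section 4 over all detectors, adders and cells. At each glued leaf two contributions cancel, so $\beta$ is a cocycle on $P$.

**Lemma:** *The gluing scalars can be chosen so that the cocycles $h\beta$, with $h$ in the spaces $\mathcal H$ of the detectors, span $(\Lambda^2P_1^0)^*$.*

**Proof:** Such an $h$ vanishes on all leaves. So it extends by zero to $P$, and $h\beta$ factors through $\Pi^0_1$.

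In one round, multiply the scalars at the prescribed inputs by a sign $\epsilon$ for the rows and a sign $\epsilon'$ for the columns. This is allowed because $m$ is even. We get four maps
$$\Phi_{\epsilon\epsilon'}\colon\Lambda^2P^0_1\to\bigoplus\mathcal H^*.$$
In $\sum\epsilon\epsilon'\,\Phi_{\epsilon\epsilon'}$ only the pairing of prescribed row inputs with prescribed column inputs survives. Take $g\otimes e\otimes n$ in row $p$ and $n'\otimes e'\otimes g'$ in column $p'$. By (3) they contribute a nonzero multiple of
$$e(p')\,e'(p)\;gn'\otimes ng'\in(N\#N)_2$$
in position $(p,p')$. By (4.3), $\mathcal H$ separates these positions. All types occur in a round, and $D_1\to\operatorname{Hom}(N_1,N_2)$ is injective by duality. Hence the alternating sum is injective.

On any given subspace, one of the four maps therefore has rank at least a quarter of the dimension. So we can choose the signs round by round to shrink the common kernel by a factor $3/4$. After $O(\log T)$ rounds it is zero. $\square$

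**(6.2) Passing to level $a$.** Choose $W\subset W_1\subset\hat W$ with $\dim W_1=2m$ and $\dim\hat W=2a+1$. Choose a hyperplane $H\subset\hat W$ with $H\cap W_1=W$. Put $\hat M=\mathcal M(\hat W)^{(2)}$. Let $X$ be the set of subspaces of $W_1$ not contained in $W$. We also write $X$ for the restriction of $\hat M$ to this set.

By duality, the functions in a subspace cone supported on the subspaces of a hyperplane are the multiples of their indicator, which is a linear form. Hence $X$ maps onto $D$.

Glue two copies of $\mathcal M(\hat W)$, with opposite weights, along the subspaces of $H$. Let $\hat D$ be the second Veronese algebra of the sum. The union maps onto the corresponding union for $W\subset W_1$, and the kernel is an extension of $I_{W_1}$ by $I_{H\cup W_1}$. The indicator for $H$ restricts to that for $W$. By (3.1) and (2.5), the surjections
$$\hat M\to M,\qquad X\to D,\qquad\hat D\to X\times_DX$$
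therefore have inert kernels.

**Proposition:** *There is a union $\tilde P$ of self-dual cones of level $a$, and a surjection $\tilde P\to P$. Its kernel is an extension of two direct sums of inert ideals, one summand for each cone. The algebra $\tilde P$ is standard, and it agrees with the sum of the cones in degrees $<2m$.*

**Proof:** The algebra $P$ is a fibre product of the following constituents: centres, rows, columns, the algebras $D\#S$ for adders and cells, and a copy of $M$ for each unglued leaf. Centres are joined to rows and columns along $D\#E\#D$. All other joins are along $D$.

In each constituent replace $D$ by $\hat D$ and $M$ by $\hat M$. Replace $E$ and $S$ by the cones $\hat E$ and $\hat S$ of level $a$ in the same family. The sets $X\sqcup X$, $\Gamma_M\cup X$, $\Gamma_E$ and $\Gamma_S$ are independent in degree $m+1$. So Corollary (2.3) gives a self-dual cone containing their product, which we call a *block*. It maps onto the constituent with inert kernel.

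For a join along $D$ at $x$, the block has the *port* $X\times\{x\}$. For a join along $D\#E\#D$ it has a port $X\times\Gamma_E\times X$. In a centre, use the second copy of $X$ in one factor for the columns. Then the ports of each block are disjoint.

At each join insert a *buffer*, glued to the two blocks along their ports. For a join along $D$ the buffer is $\hat D$. Otherwise it is the cone obtained from $\hat D\#\hat E\#\hat D$, with one port using the first copies of $X$ and the other using the second copies.

Scale the blocks so that the port at $x$ has $\eta_x$ times the weights of $X$. This is possible because passing to level $a$ does not change weights. The opposite signs of rows and columns are supplied by our choice of ports in the centre. Since $c^a=c^m$, the scalars of (6.1) satisfy the gluing condition at level $a$.

A buffer maps onto the fibre product of its two ports, with inert kernel. So $\tilde P$ maps onto the fibre product of the blocks, and this maps onto $P$. The two kernels are the stated direct sums. The last assertions follow from (2.4) and (2.3). $\square$

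**(6.3) The second feeding.** Call a block *initial* if it belongs to a cell in the first layer of a network. To each cone of $\tilde P$ we assign a space of its linear forms:

- for an initial block, all linear forms;
- for another block, those mapping to zero in its constituent, or in $D$ in the case of a leaf;
- for a buffer, those vanishing on its ports.

Choose unglued points of the cone forming a basis of the dual of this space. These are the new terminals. Taking the three cases in order shows that together they form a basis of $\tilde P_1^*$.

As pieces of $\tilde P$ we take the old pieces, with their internal buffers, and the sets of buffers between two old pieces. The form dual to a non-initial terminal is supported on its own cone and the adjacent buffers. For an initial terminal of the old group $G$, the dual form is supported on $Z(G)$ and the adjacent buffers.

The new groups have $b\dim D_1$ inputs. For each old group choose that many initial terminals whose dual forms give a basis of its part of $P^0_1$. They form its *principal* batch. Divide the other terminals into batches piece by piece, keeping the initial ones apart. Prescribe the new groups bijectively for the principal batches.

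We check the hypotheses of (5.2) with $s=39$.

- An old group carries $O(T^8)$ batches, of which $O(1)$ are initial. Every other piece carries $O(T)$. In total there are $O(T^{38})$.
- An old group lies in the support of $O(T^8)$ batches, a band in that of $O(T)$, and a core or a set of adders in that of $O(1)$.
- Declare heavy the batches in cores, and the initial batches of groups feeding an old heavy batch. There are $O(T^{11})$ of them.
- The support of any other batch contains or is adjacent to $O(T^8)$ old groups and $O(T^9)$ other pieces. So it meets $O(T^{16})$ batches.
- For a heavy batch one must add $O(T^{25})$ bands and $O(T^{26})$ sets of adders. So it meets $O(T^{26})$ batches.

For an old batch $B$ let $Z^*(B)$ be the union of the sets $Z(G)$ of its feeders. By the same count we may take these sets as $\mathcal F$.

We use adders over $\mathbb F_{q'}$. Let $A$ be the algebra given by version (II), and put $V=A_1$.

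The determinant of $V\to P^0_1$ is multi-affine in the signs of the scalars at the prescribed inputs. The coefficient of the product of all these signs is nonzero. So we can choose them such that
$$V\xrightarrow{\ \sim\ }P_1^0.\tag{7}$$
We write $\beta$ also for its pull-back to $A$.

## 7. The cocycles of the cone

**(7.1)** We record two consequences of (5.2).

**(a)** A combination of dual forms of one new batch has a tail supported in $Z(G')$, for some new group $G'$. It can be chosen to avoid any given collection of sets $Z^*(B)$ and $Z(G'')$, with $G''$ new, whose number is bounded in terms of $q$.

**(b)** Let $B$ be an old batch and $G'$ a new group. Then $Z(G\setminus B)$ intersects $Z(G')$ for at most $(r+1)^2$ feeders $G$ of $B$.

Statement (a) is contained in (5.4). For (b), at most $r+1$ batches fed by $G'$ intersect $Z^*(B)$. The old pieces in the support of each of them lie in $Z(G_1)$ for a single old group $G_1$. So (5.2)(3) for the first feeding applies.

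**(7.2) Theorem:** *Every cocycle on $A$ is a multiple of $\beta$.*

**Proof:** By (a) and (5.3), the map $A\to P$ is onto in degrees $\ge2$. So in degree two the claim follows from (7) and Lemma (6.1). Since $\tau_A$ is generated in degree two, it remains to treat a cocycle $\gamma$ of degree $k$ with $3\le k\le m+1$.

The space $V$ injects into all quotients considered below. So, by (1), $\gamma$ descends modulo the relevant ideal $I$ as soon as $\gamma(I_{k-1},y)=0$ for $y$ in a spanning set. We take forms $y$ coming from a single new group.

*Step 1: reduction to $P$.* For a new adder, (6) shows that $\mathfrak t$ is an inert ideal of $\mathbb C[\mathfrak t_1,y]$. So $\gamma(\mathfrak c,y)=0$. Thus $\gamma$ descends to the subalgebra generated by $V$ in the product of $\tilde P$ and the new groups.

Let $I$ be a new group. Let $W$ be spanned by $y$, the forms in $V$ coming from this group, and the dual forms of the batches it feeds. Then $I$ is an inert ideal of $\mathbb C[W]$. By (a), Lemma (5.3) applies, and (2.4) gives $\gamma(I,y)=0$.

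The same argument removes the inert ideals of the buffers, and then those of the blocks. For these, $W$ is spanned by $y$ and the dual forms of the terminals on the cone in question. So $\gamma$ descends to $\mathbb C[V]\subset P$.

We pull $\gamma$ back to $\mathbb C[V^+]\subset P^+$, where $V^+$ is the inverse image of $V$. It vanishes when one argument lies in $\mathfrak n_x$ for a glued point $x$. From now on the linear forms in these ideals are included among the forms $y$.

*Step 2: the old adders.* Fix an adder of the old batch $B$, and a form $y$. By (b) and (5.2), the subalgebra $\mathfrak t$ of (5.4) is available. Let $W$ be spanned by $y$, the dual forms of the principal batches of the feeders of $B$, and the linear forms in the $\mathfrak n_x$ within $Z^*(B)$. It contains $\mathfrak t_1$. By (a) we have the cocycle $\gamma_W$.

At an unglued point $x$ of the adder, $\mathfrak n_x$ is a good $\mathfrak t$-module. So
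$$\gamma_W(f,n)=|f|\,\lambda_x(fn)\qquad(f\in\mathfrak t,\ n\in\mathfrak n_x).\tag{8}$$
The functional $\lambda_x$ does not depend on $y$, since any two choices of $\mathfrak t$ contain a third.

Elements of $\mathfrak n\#I_\Xi\subset\mathfrak t$ are sums of elements of leaves. On the other leaves which occur, $\mathfrak t$ acts through points different from $x$. As in (4.1), it follows that (8) holds for $f$ in the unglued leaves of the adder, and that $\lambda_x(\mathfrak n')=0$. It also holds for the form $y'$ of (6). Indeed, for $f\in\mathfrak t_1$,
$$\gamma_W(y',fn)=\gamma_W(y'f,n)+\gamma_W(y'n,f)=2\lambda_x(y'fn)-\lambda_x(y'fn).$$

Finally, $\gamma_W$ vanishes on $\mathfrak t\times\mathfrak t$ and on $\mathfrak t\times\{y'\}$. In particular $\sum\lambda_x\otimes\mathrm{ev}_x$ kills the $N$-valued functions of degree $k$ on the adder which vanish at its glued points. So the $\lambda_x$ can be completed, at the glued points, to a family as in Lemma (4.1). The corresponding multiple of the cocycle of the adder agrees with $\gamma$ on $\mathfrak c_{k-1}\times V^+$.

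Subtract these multiples for all adders. The remainder $\gamma'$ descends to the subalgebra generated by $V^+$ in the product of the detectors and the old groups.

*Step 3: detectors and old groups.* On the principal dual forms, the value in an unglued leaf $x$ is obtained from the value in $D_1$ by a section depending only on $x$. This is because these forms vanish at the terminals of the block of $x$.

Let $w\in\Pi_1$ be dual to an old terminal in the batch $B$, with its unglued leaves given by these sections. Each regular feeder $G$ at an atom of $\ell_0$ gives $s_1$, supported in $Z(G\setminus B)$, such that $w+s_1$ is a combination of principal dual forms of $G$, up to glued leaves. By (a) there is then $s_2$ with $w+s_1+s_2\in V^+$.

We use the sums $s_1+s_2$ as tails. They can avoid any $2m+10$ sets $Z(G')$, old or new: each set excludes at most $(r+1)^2$ feeders, and $\ell_0$ has at least $q+1$ atoms.

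Now fix a factor $F$ of the product. Its linear forms lie in a space $W_0$, supported in a single old $Z(G)$, which is spanned by such forms $w$, principal dual forms and leaves. So (5.3) applies to $W_0$ and to $W_0+\mathbb Cy$, and gives a cocycle $\gamma_F$ on $F$. The difference between $y$ and its component $y_F$ annihilates $F$. By (1),
$$\gamma'(f,y)=\gamma_F(f,y_F)\qquad(f\in F_{k-1}).$$
Hence $\gamma'=\sum\gamma_F$.

For a detector, $\gamma_F$ is a multiple of $\beta_\Pi$ by Theorem (4.2). For a group, apply Lemma (4.1). A network is the union of its cells, so the relations among its points are sums of relations in the cells. Thus $\gamma_F$ is a sum of multiples of the cocycles of the cells.

*Step 4: the multipliers agree.* We have shown that $\gamma=\sum h_i\beta_i$, where $i$ runs through the detectors, adders and cells, and $|h_i|=m-k$. For $k=m+1$ this gives $\gamma=0$.

Let $k\le m$, and let $x$ in constituent $i$ be glued to $x'$ in constituent $i'$ with scalar $c$. Since $\gamma$ vanishes on the common ideal $\mathfrak n_x$,
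$$\eta_x\,\psi\big(h_i(x)\,n\big)+c^k\eta_{x'}\,\psi\big(h_{i'}(x')\,n\big)=0\qquad(n\in N_k).$$
With $\eta_x=-c^m\eta_{x'}$ this says that $h_{i'}(x')=c^{m-k}h_i(x)$ in $D$.

For $k=m$ the $h_i$ are therefore one constant, since the constituents are connected. For $k<m$ they define an element of $P^0$, which lifts to some $h\in A$ by (7). The ideals $\mathfrak n_x$ annihilate every $\beta_i$, so $\gamma=h\beta$. $\square$

**(7.3) Proof of the main theorem:** Let $R$ be the restriction of $A$ to its unglued points. By (2.3) and (5.4) it is a standard self-dual cone of level $a=3m$. The points glued in the second feeding are independent in degree two. Together with (6.2) this shows that $A\to R$ is bijective in degrees $<2m$.

So $\beta$ is a cocycle on $R$, and by (7.2) it generates all cocycles. Proposition (2.2) gives a reduced Gorenstein curve germ with smooth branches, torsion free $\Omega^1$ and $T^1=0$. Its embedding dimension is $\dim V>1$, so it is singular. $\square$
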